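# SMALL NOISE LIMITS OF INVARIANT DENSITIES AND SRB MEASURES: AN ENTROPY GAP

Claude

*Autonomous unpublished manuscript*

**Abstract:** We consider a smooth nondegenerate diffusion with small noise, assuming nothing about the limiting o.d.e. beyond dissipativity. We ask when a limit point $\mu$ of its invariant measures is an SRB measure, as Kolmogorov's selection principle predicts. We prove an entropy gap: a component of $\mu$ that violates Pesin's formula contributes to the expansion rate of the diffusion at most the sum of its positive Lyapunov exponents *with the smallest one omitted*. In dimension three it contributes nothing. There, $\mu$ has an SRB component whenever the top exponent of the diffusion stays above a positive constant. As an application, every smooth pseudo-hyperbolic attractor whose volume expanding bundle has dimension at most three carries an SRB measure. This includes the wild attractors of Turaev and Shilnikov.

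## 1. Introduction

A chaotic o.d.e. has uncountably many invariant measures. Kolmogorov's proposal for choosing among them, recorded in [ER], is to add noise, take the invariant measure of the resulting diffusion, and let the noise vanish. The chosen measure is expected to be a Sinai–Ruelle–Bowen (SRB) measure, that is, absolutely continuous along unstable manifolds.

Large deviations settle a part of this problem. Following Freidlin and Wentzell [FW], Sheu [Sh] and Day [Da], Biswas and Borkar [BB] showed that the invariant density behaves like $\exp(-W/\epsilon^2)$ when the only limit sets are finitely many equilibria. Results of this kind place the limit on the set $\{W=0\}$. They do not identify it when that set is a chaotic attractor.

For uniformly hyperbolic attractors the limit is the SRB measure [Ki], and the same holds for Hénon-like maps with bounded noise [BV]. The general criterion is due to Cowieson and Young [CY]. The noisy system satisfies Pesin's entropy formula [LY2], and the formula survives in the limit if the sum of the positive exponents converges to that of the limit measure. This convergence can be verified under suitable domination; see also [CMY]. It can fail in the presence of tangencies. Indeed, an attracting figure-eight selects the Dirac mass at its saddle, which is not SRB.

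Our aim is to treat the case where the exponents do jump. We show that the jump is either large or harmless: a component of the limit that violates Pesin's formula must lose at least a whole positive exponent. No hyperbolicity or domination is assumed, and the dimension is arbitrary.

The closest results are deterministic. Burguet [Bu2] bounded the entropy of empirical measures from below by the exponents of Lebesgue typical points. On surfaces, Burguet [Bu3] and Buzzi, Crovisier and Sarig [BCS1], [BCS2] obtained SRB measures from positive exponents. They used Yomdin's theory to show that stretches of orbit without net expansion produce no entropy, and that idea is the starting point here. In higher dimension, Ben Ovadia and Burguet [BOB] constructed measures that are absolutely continuous on disks inside unstable manifolds. These are SRB under a further condition on the remaining exponents. Our proof also follows Yomdin charts along an orbit. Its additional ingredients are a comparison of two codes for the charts, one supplied by the quantitative Sard theorem, and a dichotomy on the rank of the limiting chart. To our knowledge the gap inequality is new even without noise, as is the application to wild attractors.

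Section 2 sets up the problem and states the main results. Section 3 turns the expansion rate into a coding cost. Section 4 passes to the small noise limit. Section 5 treats pseudo-hyperbolic attractors and shows that the results are sharp.

For recent work on $W$ and on prefactors, see [GL], [GH], [BR].

## 2. The small noise limit

Consider the diffusion in $\mathbb R^d$ given by
$$dX(t)=b(X(t))\,dt+\epsilon\,\sigma(X(t))\,dB(t).\tag{1}$$
We assume:

1. $b$ and $\sigma$ are $C^\infty$, and they and all their derivatives are bounded.
2. $\sigma\sigma^T$ is uniformly positive definite.
3. $\limsup_{|x|\to\infty}|x|^{-\beta}\,b(x)\cdot x<0$ for some $\beta\in(0,1]$.

These are the standing hypotheses of [BB] without the one on the limit sets. Any smooth vector field can be altered outside a given ball so as to satisfy 1 and 3.

Let $\Phi^\epsilon_{s,t}$ be the stochastic flow of (1), let $\Phi_t$ be the flow of $b$, and put $R=\sup\|Db\|$. The standard moment estimates for flows [Ku, Chapter 4] give, for all $r$ and $T$,
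$$\sup_{x}\ \sup_{t\le T}\ \mathbb E\Big[\max_{0\le j\le r}\ \sup_{|y-x|\le1}\|D^j\Phi^\epsilon_{0,t}(y)-D^j\Phi_t(y)\|^2\Big]\le C_{r,T}\,\epsilon^2 .\tag{2}$$

**Lemma 1:** For $0<\epsilon<1$, (1) has a unique invariant probability measure $\mu^\epsilon$, whose density satisfies $\varphi^\epsilon\le C\epsilon^{-2d}$. These measures are tight. Their limit points as $\epsilon\downarrow0$ are invariant under $\Phi_t$ and have compact support.

**Proof:** Existence, uniqueness, tightness and invariance follow from the Liapunov function $|x|^2$, as in [BB, Theorem 1]. By assumption 3, $|x|$ decreases along the flow outside a ball, so every invariant probability measure of $\Phi_t$ is carried by that ball. In the variable $(x-x_0)/\epsilon^2$, the stationary Fokker–Planck equation is uniformly elliptic with bounded coefficients. The local maximum principle [GT, Theorem 9.20] then gives $\varphi^\epsilon(x_0)\le C\epsilon^{-2d}\int\varphi^\epsilon\,dx$. $\Box$

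For a matrix $M$ with singular values $\tau_1(M)\ge\dots\ge\tau_d(M)$, write
$$|M|_\wedge=\prod_{l}\max\{1,\tau_l(M)\}=\max_{0\le k\le d}\|\wedge^kM\| .$$
This quantity is submultiplicative, and $\log|M|_\wedge$ is a $d$-Lipschitz function of $M$. Define the expansion rate of the diffusion over time $t$ by
$$\Lambda^\epsilon(t)=\frac1t\,\mathbb E\log|D\Phi^\epsilon_{0,t}(X(0))|_\wedge,\qquad X(0)\sim\mu^\epsilon .$$
Let $\lambda^\epsilon_1\ge\dots\ge\lambda^\epsilon_d$ be the Lyapunov exponents of the stochastic flow. Subadditivity gives
$$\Lambda^\epsilon(t)\ge\sum_l\max\{\lambda_l^\epsilon,0\}\quad\text{for every }t>0.\tag{3}$$

Now let $\mu$ be an invariant probability measure of $\Phi_t$. For $\mu$-a.e. $x$ we use the following notation:

- $\lambda_1(x)\ge\dots\ge\lambda_d(x)$ are the Lyapunov exponents;
- $u(x)$ is the number of positive exponents, and $\Lambda(x)$ is their sum;
- $h(x)$ is the entropy of $\Phi_1$ for the ergodic component of $x$.

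Ruelle's inequality [Ru] says that $h\le\Lambda$. Let $\mathcal S=\{h=\Lambda\}$ be the set where Pesin's formula holds. By [LS] and [LY1], an ergodic component with $u\ge1$ is SRB if and only if it is carried by $\mathcal S$. Off $\mathcal S$ we have $u\ge1$, and $\lambda_u$ is the smallest positive exponent. Put
$$H=h\ \text{ on }\mathcal S,\qquad H=\min\{h,\ \Lambda-\lambda_u\}\ \text{ off }\mathcal S .$$

**Theorem 1:** Let $\epsilon_n\downarrow0$, $\mu^{\epsilon_n}\to\mu$ and $t_n/|\log\epsilon_n|\to\infty$. Then
$$\limsup_{n}\Lambda^{\epsilon_n}(t_n)\le\int H\,d\mu .\tag{4}$$

With $h$ in place of $H$, this is the upper semicontinuity used in [CY] and [Bu2]. The new term is $\Lambda-\lambda_u$. For example, an ergodic limit is SRB as soon as $u\ge1$ and the left side of (4) exceeds $\Lambda-\lambda_u$. The earlier criterion requires it to reach $\Lambda$.

**Theorem 2:** Let $d=3$, $\epsilon_n\downarrow0$ and $\mu^{\epsilon_n}\to\mu$. If $\bar\lambda=\limsup_n\lambda_1^{\epsilon_n}>0$, then
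$$\int_{\mathcal S}h\,d\mu\ge\bar\lambda .$$
In particular, the SRB components of $\mu$ have total mass at least $\bar\lambda/R$. The same holds in any dimension if every component of positive entropy has only one positive exponent.

**Proof:** A component of positive entropy is not an equilibrium, so the flow direction gives it a zero exponent. Ruelle's inequality for $\Phi_1$ and $\Phi_{-1}$ gives it a positive and a negative exponent. For $d=3$ it therefore has $u=1$. Thus $H=0$ off $\mathcal S$, and $h\le R$ everywhere. Apply (3) and (4). $\Box$

Theorem 1 follows from a statement in which the process need not be stationary and the noise may vanish. Assumption 2 is not needed for it.

**Theorem 3:** Let $\epsilon_n\ge0$, $\epsilon_n\to0$ and $t_n\to\infty$. Let $X^n$ solve (1) with $\epsilon=\epsilon_n$. Suppose that $X^n(0)$ is independent of $B$, lies in a fixed ball, and has a density bounded by $e^{o(t_n)}$. Suppose also that
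$$\frac1{t_n}\int_0^{t_n}\operatorname{Law}(X^n(t))\,dt\to\mu$$
weakly, where $\mu$ is a probability measure. Then $\mu$ is invariant under $\Phi_t$, and
$$\limsup_n\frac1{t_n}\,\mathbb E\log|D\Phi^{\epsilon_n}_{0,t_n}(X^n(0))|_\wedge\le\int H\,d\mu.\tag{5}$$

To deduce Theorem 1, condition the stationary process to start in an open ball containing the support of $\mu$. This event has probability $1-o(1)$, and Lemma 1 gives the density bound. By (2) and submultiplicativity,
$$\sup_x\mathbb E\log|D\Phi^\epsilon_{0,t}(x)|_\wedge\le C(1+t).$$
Hence the conditioning changes the expansion rate by $o(1)$.

The invariance of $\mu$ in Theorem 3 is immediate from (2) and the Markov property. The next two sections prove (5).

## 3. The coding formulation

We shall follow the trajectory with a small chart, which is cut down and reparametrized at regular times. The volume lost in cutting bounds the expansion from above. It is in turn bounded by the cost of describing which piece was kept.

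Let $I=[0,1]^d$. We use two known facts about a polynomial map $P:\mathbb R^d\to\mathbb R^d$ of degree at most $r$.

**(Y1)** *The algebraic lemma* ([Yo2], [Gr], [Bu1]), applied to the graph of $P$. For $c\in\mathbb R^d$ and $\rho>0$, the set $\{y\in I:|P(y)-c|\le\rho\}$ is covered by the images of at most $C(d,r,\rho)$ maps $\psi:I\to I$ of class $C^r$. The derivatives of $\psi$ and $P\circ\psi$ of orders $1,\dots,r$ are bounded by $1$.

**(Y2)** *The quantitative Sard theorem* ([Yo1]; [YC, Chapters 7 and 9]). Let $p_1\ge\dots\ge p_d\ge1$. The image under $P$ of
$$\{y\in I:\tau_l(DP(y))\le p_l\text{ for all }l\}$$
can be covered by $C(d,r)\,p_1\cdots p_d$ unit balls.

**Lemma 2:** There is a constant $C_0=C_0(d,r)$ with the following property. Fix a grid of unit cubes in $\mathbb R^d$. Let $K\ge3$, and let $F:I\to\mathbb R^d$ be $C^r$ with $\|D^jF\|\le K$ for $1\le j\le r$. Put
$$Z=C_0K^{d/r}(\log K)^d.$$
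Then each $s\in I$ can be given a label $\alpha$, from a finite set, and a point $s'\in I$. Each label carries a grid cube $Q_\alpha$, a number $v_\alpha\ge0$ and a $C^r$ map $\psi_\alpha:I\to I$, such that:

(a) $\psi_\alpha(s')=s$, $\ F(s)\in Q_\alpha$, and $v_\alpha\le\log|DF(s)|_\wedge+C_0$;

(b) $\|D\psi_\alpha\|\le\frac12$, and $\|D^j(F\circ\psi_\alpha)\|\le1$ for $1\le j\le r$;

(c) each cube is carried by at most $Z$ labels, and $\sum_\alpha e^{-v_\alpha}\le Z$.

The choices can be made Borel in $(F,K,s)$.

**Proof:** Here $C$ denotes constants depending only on $d$ and $r$. Cut $I$ into $\lceil K^{1/r}\rceil^d$ equal subcubes, and let $\theta$ be the homothety from $I$ onto one of them. Then $\|D^r(F\circ\theta)\|\le1$. Taylor's formula gives a polynomial $P$ of degree at most $r$ with
$$\|F\circ\theta-P\|_{C^r}\le C.$$

For a grid cube $Q$ with center $c$, the set $(F\circ\theta)^{-1}(Q)$ lies in $\{|P-c|\le C\}$. Cover the latter by the maps $\psi$ of (Y1). The derivatives of
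$$F\circ\theta\circ\psi=P\circ\psi+(F\circ\theta-P)\circ\psi$$
of orders $1,\dots,r$ are bounded by $C$. Cut the domain of each $\psi$ into $C$ equal subcubes and rescale. Composing with $\theta$, we obtain at most $C$ maps that satisfy (b) and cover $\theta(I)\cap F^{-1}(Q)$.

Given $s$, choose $\theta$ and $y$ with $s=\theta(y)$. Let $Q$ contain $F(s)$, and choose one of the maps just built whose image contains $s$. Put
$$n_l=\lceil\log^+\tau_l(DP(y))\rceil .$$
The label of $s$ consists of $\theta$, $Q$, the chosen map and the vector $(n_l)$. Set $v_\alpha=\sum_l n_l$. Since $\log|\cdot|_\wedge$ is Lipschitz,
$$v_\alpha\le\log|D(F\circ\theta)(y)|_\wedge+C\le\log|DF(s)|_\wedge+C .$$
This gives (a).

There are at most $C(\log K)^d$ vectors $(n_l)$, which gives the first part of (c). For fixed $\theta$ and $(n_l)$, (Y2) shows that at most $Ce^{\sum n_l}$ cubes $Q$ occur. This gives the second part.

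For measurability, take $P$ to be the first suitable polynomial in a list of those with rational coefficients. Only countably many maps then occur, and we fix a Borel right inverse for each. $\Box$

**Choice of parameters.** Fix $\eta>0$, and choose $r\ge2$ with $dR/r\le\eta/2$. Next choose $T\ge1/\eta$, write $f=\Phi_T$, and on $\{u\ge1\}$ put
$$w'(x)=\log\max_{0\le k<u(x)}\|\wedge^kDf(x)\| .$$
We take $T$ so large that
$$\frac dr(RT+2)+d\log(RT+2)+\log(2C_0)+C_0\le\eta T,\tag{6}$$
$$\int_{\{u\ge1\}}|w'-T(\Lambda-\lambda_u)|\,d\mu\le\eta T.\tag{7}$$
The second condition can be met by Oseledets' theorem and dominated convergence.

Let $\delta\le d^{-1/2}$ be small, as specified at (9) below. Take a grid of half-open cubes of side $\delta$ whose boundaries are $\mu$-null. Write $Q(x)$ for the cube containing $x$. For an integer $m$, let
$$q(Q_1\mid Q_{-m},\dots,Q_0)=\mu\big(f(x)\in Q_1\ \big|\ f^k(x)\in Q_k,\ -m\le k\le0\big),$$
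with $q=0$ when the condition has measure zero. Put
$$J(x)=-\log q\big(Q(fx)\mid Q(f^{-m}x),\dots,Q(x)\big).$$

Only finitely many cubes have positive mass. As $m\to\infty$, $J$ therefore converges in $L^1(\mu)$ to the conditional information function. The Birkhoff average of that function is the entropy of the grid partition for the $f$-ergodic component of $x$ (see [Pa]), and so is at most $Th(x)$. Writing $\bar J$ for the Birkhoff average of $J$, we can thus fix $m$ with
$$\int(\bar J-Th)^+\,d\mu\le1\le\eta T.\tag{8}$$

**The charts.** Let $U$ be uniform on $[0,T]$ and independent of everything else. Put $N=\lfloor t_n/T\rfloor$ and
$$g_0=\Phi^{\epsilon_n}_{0,U},\qquad g_i=\Phi^{\epsilon_n}_{U+(i-1)T,\;U+iT}\quad(1\le i<N).$$
Let $x_0=X^n(0)$ and $x_{i+1}=g_i(x_i)$. Because of the random offset $U$, the average of the laws of $x_1,\dots,x_{N-1}$ converges to $\mu$.

We construct maps $\gamma_i:I\to\mathbb R^d$ and points $s_i\in I$ such that
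$$\gamma_i(s_i)=x_i,\qquad\|D^j\gamma_i\|\le\delta\quad(1\le j\le r).$$
Let $\gamma_0$ be the homothety onto the closure of $Q(x_0)$. Given $\gamma_i$, set $F_i=\delta^{-1}g_i\circ\gamma_i$. By the chain rule, its derivatives of orders $1,\dots,r$ are bounded by
$$K_i=3+\sup\|Dg_i\|+C_r\,\delta\max_{1\le j\le r}\sup\|D^jg_i\|,$$
where the suprema are over the unit ball about $\gamma_i(0)$. Apply Lemma 2 to $F_i$, $K_i$ and $s_i$, with the grid rescaled by $\delta^{-1}$. It gives a number $Z_i$, a label $\alpha_i$ and a point $s_{i+1}$. Put
$$\gamma_{i+1}=g_i\circ\gamma_i\circ\psi_{\alpha_i}.$$
By (b), $\gamma_{i+1}$ satisfies the required bounds.

Given $U$, the map $g_i$ is independent of $\gamma_i$. Hence (2) gives $\mathbb EK_i\le3+e^{RT}+C_{r,T}\delta+o(1)$, uniformly in $i$. We choose $\delta$ so that
$$\mathbb EK_i\le5e^{RT}\quad\text{for all large }n.\tag{9}$$

Define
$$A_i=\delta^{-1}D\gamma_i(s_i),\qquad G_i=D\psi_{\alpha_i}(s_{i+1}),$$
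$$L_i=-\log|\det G_i|,\qquad w_i=\log|Dg_i(x_i)A_i|_\wedge .$$
Then $A_0$ is the identity, and
$$A_{i+1}=Dg_i(x_i)A_iG_i,\qquad\|A_i\|\le1,\qquad\|G_i\|\le\tfrac12.\tag{10}$$
If the $G$'s are invertible, then
$$D(g_{l-1}\circ\dots\circ g_i)(x_i)A_i=A_l(G_i\cdots G_{l-1})^{-1}.$$
All singular values of the last factor are at least $1$, while $|A_l|_\wedge=1$. Consequently
$$\log|D(g_{l-1}\circ\dots\circ g_i)(x_i)A_i|_\wedge\le L_i+\dots+L_{l-1}.\tag{11}$$
This holds trivially if one of the $G$'s is singular.

Finally, put $J_i=-\log q(Q(x_{i+1})\mid Q(x_{i-m}),\dots,Q(x_i))$. For $i<m$ we take $q=0$, so that $J_i=\infty$.

**Lemma 3:** As $n\to\infty$,
$$\mathbb E\sum_{i<N}L_i\le\mathbb E\sum_{i<N}\min\{w_i,J_i\}+N\eta T+o(t_n).$$

**Proof:** Condition on $U$ and on the Brownian path. The word
$$\omega=(Q(x_0),\alpha_0,\dots,\alpha_{N-1})$$
is then a function of $x_0$ taking finitely many values. The letters preceding $\alpha_i$ determine $\gamma_i$, $Z_i$ and the cubes $Q(x_0),\dots,Q(x_i)$. Give a label $\alpha$ at step $i$ the weight
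$$c_i(\alpha)=\frac{e^{-v_\alpha}+q(\delta Q_\alpha\mid Q(x_{i-m}),\dots,Q(x_i))}{2Z_i}.$$
The two parts of Lemma 2(c) give $\sum_\alpha c_i(\alpha)\le1$. Summing over the letters from last to first, we get
$$\sum_\omega\prod_ic_i(\alpha_i)\le C\delta^{-d},$$
the right side being a bound for the number of possible initial cubes.

Let $E_\omega$ be the set of initial points with word $\omega$, and let
$$\Psi_\omega=\gamma_0\circ\psi_{\alpha_0}\circ\dots\circ\psi_{\alpha_{N-1}}.$$
On $E_\omega$ we have $x_0=\Psi_\omega(s_N)$ and $|\det D\Psi_\omega(s_N)|=\delta^de^{-\sum L_i}$. The map $x_0\mapsto s_N$ is a right inverse of $\Psi_\omega$, and the critical values of $\Psi_\omega$ form a null set. The area formula therefore gives
$$\int_{E_\omega}e^{\sum L_i}\,dx_0\le\delta^d .$$
Using the bound on the initial density, we obtain
$$\mathbb E\exp\sum_{i<N}\big(L_i+\log c_i(\alpha_i)\big)\le e^{o(t_n)}.$$

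By Lemma 2(a),
$$-\log c_i(\alpha_i)\le\min\{w_i,J_i\}+\log(2Z_i)+C_0 .$$
By (9), Jensen's inequality and (6), $\mathbb E\log(2Z_i)+C_0\le\eta T$. Applying Jensen's inequality to the exponential bound above proves the lemma. $\Box$

## 4. Proof of Theorem 3

Pass to a subsequence along which the left side of (5) is a limit, and call it $\Lambda_*$. The proof rests on two further lemmas.

**Lemma 4:** There is a stationary sequence $(x_k,A_k,G_k)_{k\in\mathbb Z}$ in which $x_0$ has law $\mu$, and
$$x_{k+1}=f(x_k),\qquad A_{k+1}=Df(x_k)A_kG_k,\qquad\|A_k\|\le1,\qquad\|G_k\|\le\tfrac12 .$$
Moreover, the variables
$$L=-\log|\det G_0|,\qquad w=\log|Df(x_0)A_0|_\wedge,\qquad Y=\min\{w,J(x_0)\}$$
satisfy $0\le Y\le L$ and
$$T\Lambda_*\le\mathbb EY+\eta T,\qquad\mathbb E[L-Y]\le\eta T.\tag{12}$$

**Proof:** Choose $i$ uniformly from $\{1,\dots,N-1\}$. Consider the shifted sequence $(x_{i+k},A_{i+k},G_{i+k})_{k\in\mathbb Z}$ of Section 3, filled with zeros where it is undefined. The law of $x_i$ tends to $\mu$ and the matrices are bounded, so the laws of these sequences are tight. Take a weakly convergent subsequence. The limit is stationary, and (2) and (10) give the stated recursions.

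By (2), replacing $Dg_i$ by $Df$ changes $w_i$ by $o(1)$ in $L^1$. After this replacement, $\min\{w_i,J_i\}$ is a bounded function of finitely many coordinates. It is continuous almost surely under the limit law, because the cube boundaries are $\mu$-null. Hence
$$\frac1N\,\mathbb E\sum_{i<N}\min\{w_i,J_i\}\to\mathbb EY .$$

Apply (11) with $i=0$ and $l=N$. The time remaining up to $t_n$ is at most $2T$, so
$$\mathbb E\log|D\Phi^{\epsilon_n}_{0,t_n}(X^n(0))|_\wedge\le\mathbb E\sum_{i<N}L_i+O(1).$$
Lemma 3 now gives the first inequality in (12). Since $-\log|\det G|$ is nonnegative and lower semicontinuous on $\{\|G\|\le\frac12\}$, Lemma 3 also gives the second. The derivation of (11) applies to the limit sequence and gives $w\le L$. $\Box$

From now on we work with this stationary sequence. A bar denotes conditional expectation given the shift invariant $\sigma$-field, which equals the Birkhoff average. The functions $h,\Lambda,u,H$ are evaluated at $x_0$ and are shift invariant.

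**Lemma 5:** Almost surely $\operatorname{rank}A_0\le u$, and the event $\mathcal R=\{\operatorname{rank}A_0=u\}$ is shift invariant. Moreover,
$$\bar L\ge T\Lambda\ \text{ on }\mathcal R,\qquad w\le w'(x_0)\ \text{ off }\mathcal R .$$

**Proof:** The recursion gives
$$Df^{-k}(x_0)A_0=A_{-k}G_{-k}\cdots G_{-1},$$
which has norm at most $2^{-k}$. The range of $A_0$ is therefore contained in the unstable Oseledets space of $x_0$, which has dimension $u$. By (12), $L$ is integrable, so every $G_k$ is invertible. Thus the rank of $A_k$ does not depend on $k$.

On $\mathcal R$ the range of $A_0$ is the whole unstable space. Hence
$$\frac1k\log\|\wedge^u(Df^k(x_0)A_0)\|\to T\Lambda,$$
and (11) gives $\bar L\ge T\Lambda$.

Off $\mathcal R$ we have $\wedge^kA_0=0$ for $k\ge u$. Since $\|A_0\|\le1$, it follows that $w\le w'(x_0)$. $\Box$

**Proof of Theorem 3:** We always have $\bar Y\le\bar J$. On $\mathcal R$, Lemma 5 gives
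$$T(\Lambda-h)\le(\bar L-\bar Y)+(\bar J-Th)^+ .$$
Both terms on the right are nonnegative. By (12) and (8),
$$\mathbb E[\Lambda-h;\ \mathcal R]\le2\eta.\tag{13}$$
Thus Pesin's formula nearly holds where the chart has full rank.

Next we bound $\bar Y$. On $\mathcal R$,
$$\bar Y\le Th+(\bar J-Th)^+.$$
Off $\mathcal R$ we also have $\bar Y\le\overline{w'}$, so
$$\bar Y\le T\min\{h,\Lambda-\lambda_u\}+(\bar J-Th)^++\big|\overline{w'}-T(\Lambda-\lambda_u)\big| .$$
The minimum is at most $H$, and $h=H$ on $\mathcal S$. From (7), (8) and (12) we conclude that
$$\Lambda_*\le\int H\,d\mu+\mathbb E\big[h;\ \mathcal R\cap\{x_0\notin\mathcal S\}\big]+3\eta .$$

Now use $h\le dR$, Ruelle's inequality and (13). For every $\kappa>0$, Markov's inequality gives
$$\Lambda_*\le\int H\,d\mu+dR\Big(\mu\{0<\Lambda-h<\kappa\}+\frac{2\eta}{\kappa}\Big)+3\eta .$$
This inequality involves none of $r,T,\delta,m$. Let $\eta\downarrow0$ and then $\kappa\downarrow0$. This proves Theorem 3, and with it Theorems 1 and 2. $\Box$

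## 5. Application to pseudo-hyperbolic attractors

Let $\Omega$ be a compact invariant set that is asymptotically stable. Following [TS1], [TS2], call it *pseudo-hyperbolic* if there is a continuous invariant splitting $T_\Omega\mathbb R^d=E^s\oplus E^{cu}$, with $k=\dim E^{cu}$ constant, and there are $C,c>0$ such that for $t\ge0$,
$$\|D\Phi_t|_{E^s}\|\le Ce^{-ct},\qquad\|D\Phi_t|_{E^s}\|\,\|(D\Phi_t|_{E^{cu}})^{-1}\|\le Ce^{-ct},$$
$$|\det D\Phi_t|_{E^{cu}}|\ge C^{-1}e^{ct}.$$

The case $k=2$ is that of the Lorenz attractor. For $k=3$, the bundle $E^{cu}$ may contain contracting directions with no further dominated splitting. Homoclinic tangencies can then occur persistently, as they do in the wild spiral attractor of [TS1].

**Theorem 4:** Let $\Omega$ be pseudo-hyperbolic with $k\le3$.

(a) $\Omega$ carries an ergodic SRB measure of positive entropy.

(b) Let $\mu$ be a limit point of $\mu^\epsilon$ as $\epsilon\downarrow0$, with $\mu(\Omega)>0$. Then SRB components carry a positive part of $\mu|_\Omega$. If $k=2$, they carry all of it.

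The main case is $k=3$. For Lorenz-type models, results of the kind in (b) go back to [Ki].

Put $\chi=\lambda_1+\dots+\lambda_k$. By domination, this is the sum of the exponents in $E^{cu}$, so $\chi\ge c$ on $\Omega$. Fix a compact neighborhood $O_0$ of $\Omega$ inside its basin.

**Lemma 6:** In the setting of Theorem 3, suppose that $X^n(0)\in O_0$ and $\epsilon_n^2t_n\to0$. Then $\mu(\Omega)=1$, and
$$\liminf_n\frac1{t_n}\,\mathbb E\log|D\Phi^{\epsilon_n}_{0,t_n}(X^n(0))|_\wedge\ge\int\chi\,d\mu .$$

**Proof:** Extend the splitting continuously to a neighborhood of $\Omega$. Let $\mathcal C_x$ be the set of $k$-planes that are graphs of linear maps $E^{cu}_x\to E^s_x$ of norm at most $1$. Let $\chi_T$ be a bounded continuous extension to $\mathbb R^d$ of $\log|\det D\Phi_T|_{E^{cu}}|$.

By domination there is a constant $C_1$ such that the following holds for all large $T$, all $x\in\Omega$ and all $P\in\mathcal C_x$. The plane $D\Phi_T(x)P$ is the graph of a map of norm at most $\frac12$, and
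$$\log|\det D\Phi_T(x)|_P|\ge\chi_T(x)-C_1 .$$

Fix such a $T$. By compactness and asymptotic stability, there are an arbitrarily small neighborhood $O$ of $\Omega$ and a $\kappa>0$ with the following property. Suppose that $x\in O$, and that the value and derivative of a map $g$ at $x$ are within $\kappa$ of those of $\Phi_T$. Then $g(x)\in O$, the derivative $Dg(x)$ maps $\mathcal C_x$ into $\mathcal C_{g(x)}$, and
$$\log|\det Dg(x)|_P|\ge\chi_T(x)-C_1-1\qquad(P\in\mathcal C_x).$$

Sample the trajectory at the points $x_i$ of Section 3, with a last incomplete step up to $t_n$. By (2) and Chebyshev's inequality, with probability $1-O(\epsilon_n^2t_n)$ every step is within $\kappa$ of the deterministic one, in value and derivative along the trajectory. If $\kappa$ is small enough, on this event the sampled trajectory enters $O$ after a bounded number of steps and stays there. Since $O$ is arbitrarily small, $\mu(\Omega)=1$.

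On the same event, follow a plane of the cone from the entrance time. The omitted initial and final steps have bounded derivatives and bounded inverse derivatives. Hence
$$\log|D\Phi^{\epsilon_n}_{0,t_n}(x_0)|_\wedge\ge\sum_{1\le i<N}\chi_T(x_i)-N(C_1+1)-O(1).$$
Off this event the left side is nonnegative. Since $\int\chi_T\,d\mu=T\int\chi\,d\mu$, the lower limit in the lemma is at least $\int\chi\,d\mu-(C_1+1)/T$. Let $T\to\infty$. $\Box$

**Proof of Theorem 4:** For (a), take $\epsilon_n=0$ and $X^n(0)$ uniform on $O_0$. Choose $t_n\to\infty$ so that the averaged laws converge, to $\nu$ say.

For (b), let $\mu^{\epsilon_n}\to\mu$. Take $t_n=1/\epsilon_n$, and let $X^n(0)$ have law $\mu^{\epsilon_n}$ conditioned on $O_0$. Invariant measures give no mass to $O_0\setminus\Omega$, so $\mu^{\epsilon_n}(O_0)\to\mu(\Omega)$. Lemma 1 then gives the density bound. The averaged laws are dominated by $\mu^{\epsilon_n}/\mu^{\epsilon_n}(O_0)$, so they are tight. Any limit $\nu$ satisfies $\nu\le\mu/\mu(\Omega)$, and $\nu(\Omega)=1$ by Lemma 6. Hence $\nu=\mu|_\Omega/\mu(\Omega)$.

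In both cases, Lemma 6 and Theorem 3 give
$$\int(\chi-H)\,d\nu\le0.\tag{14}$$
We claim that $H<\chi$ almost everywhere off $\mathcal S$. If $h=0$, then $H=0<\chi$. If $h>0$, the component is not an equilibrium. The zero exponent of the flow direction then belongs to $E^{cu}$, so $1\le u\le k-1\le2$. There are two cases:

- If $u=1$, then $H=0<\chi$.
- If $u=2$, then $k=3$ and $\chi=\lambda_1+\lambda_2>\lambda_1\ge H$.

This proves the claim, and (14) gives $\nu(\mathcal S)>0$. On $\mathcal S$ we have $h=\Lambda\ge\chi>0$, so the components carried by $\mathcal S$ are SRB and have positive entropy.

If $k=2$, the exponents in $E^{cu}$ on $\mathcal S$ are $\lambda_1$ and $0$. Hence $H=\chi$ there, and (14) forces $\nu(\mathcal S)=1$. $\Box$

Part (a) also applies to $C^\infty$ flows on manifolds: embed a neighborhood of $\Omega$ in Euclidean space and add a strong normal contraction. By suspension, it applies to attractors of $C^\infty$ diffeomorphisms having a dominated splitting into a contracting bundle and an area expanding plane bundle. Discrete Lorenz attractors and periodically forced Lorenz attractors [TS2] are of this type.

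**Remark 1 (sharpness):** Take a planar flow with an attracting figure-eight $\Omega_2$, whose saddle $p$ has unstable eigenvalue $a>0$. The only invariant probability measure on $\Omega_2$ is $\delta_p$. Adding a contracting direction gives a three-dimensional attractor with no SRB measure. So the positivity assumption in Theorem 2 cannot be dropped.

Next take a nontrivial uniformly hyperbolic attractor $\Omega_1\subset\mathbb R^3$. If its flow is sped up sufficiently, $\Omega_1\times\Omega_2\subset\mathbb R^5$ is pseudo-hyperbolic with $k=4$. Every invariant measure on it has the form $\nu_1\times\delta_p$ and satisfies $\Lambda-h\ge a$. There is thus no SRB measure, and the bound $k\le3$ in Theorem 4 is optimal.

Now perturb the two factors independently, with initial laws and times as in Lemma 6. That lemma, applied to the first factor, bounds the limiting expansion rate below by $\int\lambda_1\,d\nu_1$. Ruelle's inequality bounds $\int H$ above by the same number. Hence (5) is an equality with a positive value, although $\mathcal S$ is null. In particular, the term of (5) coming from the complement of $\mathcal S$ cannot be removed in higher dimension.

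**Remark 2:** Theorems 2 and 4 produce SRB components of the limit. They do not assert that the whole family $\mu^\epsilon$ converges. Nor do they exclude a further non-SRB part, except when $\mu$ is ergodic or, on $\Omega$, when $k=2$. It would be of interest to know whether such a part can occur for generic drifts.
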